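\documentclass[11pt]{amsart}
\usepackage{amssymb}
\swapnumbers
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Hy}{\mathbb H}
\newcommand{\cg}{\mathcal G}
\newcommand{\ce}{\mathcal E}
\newcommand{\cf}{\mathcal F}
\newcommand{\ch}{\mathcal H}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fq}{\mathfrak q}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\nn}{\mathbf n}
\newcommand{\ro}{\varrho}
\newcommand{\om}{\omega}
\newcommand{\ep}{\varepsilon}

\begin{document}
\title[Rigidity in foliated Plateau problems]{The Rigidity of Smooth
Solutions of Foliated Plateau Problems near Hyperbolic Metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

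\begin{abstract}
When the metric of a closed hyperbolic manifold is perturbed, its totally
geodesic submanifolds and equidistant hypersurfaces deform into minimal
submanifolds and hypersurfaces of constant curvature. We prove that their
lifts form a smooth foliation of the Grassmann bundle only if the new metric
has constant sectional curvature. In dimension three the class $C^2$
suffices, which answers a question of Alvarez for all metrics near the
hyperbolic one. For $k$-dimensional leaves, the critical Sobolev exponent of
the conjugacy is $(k+1)/2$.
\end{abstract}

\maketitle

The invariant foliations of a geodesic flow in negative curvature are rarely
smooth, and their smoothness is known to be a very rigid property, see
\cite{Gh, HK, BFL}. A higher-dimensional counterpart of the geodesic flow was
introduced by Gromov, \cite{Gr}. The totally geodesic submanifolds of a closed
hyperbolic manifold foliate its Grassmann bundle, and they persist as minimal
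submanifolds when the metric is perturbed. In dimension three, the resulting
foliations were studied by Lowe, \cite{Lo}, while Alvarez, Lowe and Smith
built similar foliations out of Labourie's surfaces of constant extrinsic
curvature, \cite{ALS, La}. The leaves are smooth, but the constructions
provide only continuity in the transversal directions. Alvarez asked whether
the smoothness of the latter foliation forces the sectional curvature to be
constant, \cite[Question 5.1]{Al}. The same question arises for the minimal
leaves. As far as we know, neither has been answered, even for small
perturbations of the hyperbolic metric.

In this paper both questions are answered affirmatively on a full
neighborhood of the hyperbolic metric. The ambient dimension is arbitrary, and
so is the codimension of the minimal leaves. We make no claim about metrics
far from the hyperbolic one.

All our work is done on the frame bundle of the hyperbolic metric, where the
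equations of the individual leaves merge into a single equation written in
terms of the constant vector fields. The first section derives this equation
and states the main Theorems \ref{main-conj} and \ref{main-fol}. Its
linearization is elliptic along the leaves only. Nevertheless, we show in
Section \ref{jacobi} that it satisfies an estimate without loss of transversal
derivatives at every order different from $(k+1)/2$, where $k$ is the
dimension of the leaves (Theorem \ref{apriori}). Thus the solution is always
regular up to this order, and it is small in high norms as soon as it is
slightly more regular.

Next we find an explicit obstruction to the existence of such regular
solutions. It detects every non-trivial deformation of the metric (Theorem
\ref{stability}), and the rigidity of regular conjugacies follows. Section
\ref{foliations} passes from the regularity of the foliation to that of the
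conjugacy. The last section relates the results and the methods to earlier
work. The obstruction is evaluated in Appendix \ref{app}.

\section{Foliated Plateau problems}\label{setting}

Let $(M,g_0)$ be a closed connected hyperbolic manifold of dimension $n\ge3$,
and let $2\le k\le n-1$. We assume that $M$ is oriented and write $Z$ for the
bundle of oriented tangent $k$-planes. The unoriented versions of our results
follow by passing to double covers. All metrics $g=g_0+h$ are of class
$C^\infty$, and their {\em neighborhoods} refer to the $C^N$-topology, with
$N$ depending on $n$ only. Norms and covariant derivatives are those of $g_0$.
The symbol $\lesssim$ means an inequality up to a constant factor.

\subsection{The frame bundle}\label{frames}
Write $G=\SO_0(n,1)$, $K=\SO(n)$, $\Hy^n=G/K$ with origin $o$, and
$M=\Gamma\backslash\Hy^n$. The oriented orthonormal frame bundle is
$\cg=\Gamma\backslash G$. The group $G$ acts on functions by
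$\pi(x)f(z)=f(zx)$, and the elements of its Lie algebra
$\fg=\Lambda^2\R^{n,1}$ are the constant vector fields on $\cg$. If
$e_0,\dots,e_n$ is the standard basis, then $X_i=e_0\wedge e_i$ are the
horizontal fields. We put $a_r=\exp rX_1$. The eigenspaces of
$\operatorname{ad}X_1$ define the grading
$$
\fg=\fg_{-1}\oplus\fg_0\oplus\fg_1,\qquad
\fg_{\pm1}=(e_0\pm e_1)\wedge\langle e_2,\dots,e_n\rangle .
$$
We use the $K$-invariant norm on $\fg$ given by the Cartan involution.

Further let $G'=\SO_0(k,1)$, $K'=\SO(k)$, and $\Hy^k=G'/K'$. Then
$Z=\cg/(K'\times\SO(n-k))$ and the $G'$-orbits project to the totally geodesic
foliation $\cf_0$ of $Z$. Its transversal directions are described by the
$G'$-invariant splitting
$$
\fg=\fg'\oplus\fq\oplus\so(n-k),\qquad
\fq=\langle e_0,\dots,e_k\rangle\wedge\langle e_{k+1},\dots,e_n\rangle .
$$
Since $k\ge2$, the $K'$-conjugates of $\fg_1\cap\fq$ span $\fq$, and those of
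$\fg_1$ span $\fg'\oplus\fq$.

\subsection{Two problems}\label{problems}
We shall treat the following conditions simultaneously.
\begin{itemize}
\item[(M)] A $k$-dimensional submanifold is minimal with respect to $g$. In
this case we put $\lambda=d=0$.
\item[(H)] Here $k=n-1$ and a number $\lambda=\tanh d\in(0,1)$ is fixed. The
shape operator of a cooriented hypersurface with respect to $g$ is required
to have determinant $\lambda^k$, or alternatively trace $k\lambda$.
\end{itemize}
One of them is fixed throughout. In the case (H), all constants below are
uniform for $\lambda$ in a compact subinterval of $(0,1)$.

A frame $z\in G$ and a small function $w_z:\Hy^k\to\R^{n-k}$ determine the
graph
$$
\Sigma_z=\Bigl\{zb\exp\Bigl(d\,X_n+\sum_{a>k}w_z^a(b)X_a\Bigr)\cdot o;\
b\in G'\Bigr\}\subset\Hy^n .
$$
If $w_z=0$, then $\Sigma_z$ is totally geodesic, or it is an equidistant
hypersurface with principal curvatures $\lambda$. So it solves our problem
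for $g_0$. We look for families of the form $w_z(b)=w(zb)$, where
$w:\cg\to\R^{n-k}$ is {\em equivariant}, i.e. $K'$-invariant and
$\SO(n-k)$-equivariant. Let us write
$$
U=(w,\ X_iw,\ X_iX_jw)_{i,j\le k},\qquad J=X_1^2+\dots+X_k^2-k .
$$
On each leaf, $J$ is the Jacobi operator $\Delta-k$ of $\Hy^k\subset\Hy^n$.

Our condition takes the form
\begin{equation}\label{equation}
\ce_h(z,U(z))=0,
\end{equation}
where $\ce_h$ is a smooth $\R^{n-k}$-valued function of the small variable $U$
and of the $1$-jet of $h$ at the corresponding point of the graph. The
function $\ce_0$ is independent of $z$. After multiplication by a constant,
we have for each $m$ and for $h$ small in $C^{m+1}$
\begin{equation}\label{structure}
\ce_0(U)=Jw+O(|U|^2),\qquad
\|\ce_h-\ce_0\|_{C^m}\lesssim\|h\|_{C^{m+1}} .
\end{equation}
Indeed, in the case (H) the first variation in $w$ of the trace of the shape
operator is $-(\cosh d)^{-2}Jw$, and at an umbilic point the variation of the
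determinant is $\lambda^{k-1}$ times that of the trace.

We denote by $Dh$ the linearization of $h\mapsto\ce_h(\cdot,0)$. In the case
(M), the variation of the Christoffel symbols gives
\begin{equation}\label{D-min}
(Dh)_a=\sum_{i\le k}\bigl(\nabla_ih_{ia}-\tfrac12\nabla_ah_{ii}\bigr),
\qquad a>k .
\end{equation}
For hypersurfaces, including the minimal ones, $Dh$ is a non-zero constant
multiple of the variation of the mean curvature
\begin{equation}\label{D-hyp}
\dot H=\sum_i\bigl(\tfrac12\nabla_\nn h_{ii}-\nabla_ih_{i\nn}\bigr)
+\lambda\Bigl(\tfrac k2h_{\nn\nn}-\sum_ih_{ii}\Bigr).
\end{equation}
Here $\nn$ is the unit normal of the unperturbed hypersurface and $i$ runs
through an orthonormal tangent frame.

The existence of the perturbed leaves goes back to \cite{Gr}. We include the
argument since we need it with a H\"older estimate.

\begin{lemma}\label{existence}
Let $0<\beta<1$. If $\|h\|_{C^4}$ is small enough, then for each $z\in G$
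there is a unique solution $w_z$ in a fixed small ball of
$C^{2,1/2}(\Hy^k)$. These solutions define an equivariant function $w$ on
$\cg$, all its derivatives along $\fg'$ are bounded, and
$$
\|U\|_\infty\lesssim\|h\|_{C^2},\qquad U\in C^\beta(\cg).
$$
\end{lemma}
\begin{proof}
Let $r$ be the distance from $o$ in $\Hy^k$. We have $J1=-k$ and
$J\cosh^\beta r\le-(1-\beta)k\cosh^\beta r$. By the maximum principle and the
Schauder estimates, $J:C^{2,1/2}\to C^{1/2}$ is an isomorphism of the uniform
H\"older spaces on $\Hy^k$, and also of these spaces multiplied by
$\cosh^\beta r$. Thus (\ref{structure}) and the contraction principle yield
the unique small solution and the bound on $U$. The uniqueness implies
$w_{zb}=w_z(b\,\cdot)$ and the equivariance. The higher derivatives along the
leaves are bounded by the interior estimates.

Now let $z'=z\exp Y$. The distance of $z'b$ from $zb$ is $\lesssim e^r|Y|$,
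where $r=\dist(o,b\cdot o)$. Hence $w_z$ solves the equation for $w_{z'}$ up to
an error whose local $C^{1/2}$-norm is
$\lesssim\min(1,e^r|Y|)\le e^{\beta r}|Y|^\beta$. The bounded function
$w_z-w_{z'}$ therefore solves a linear equation with this right hand side and
with coefficients $C^{1/2}$-close to those of $J$. The weighted estimate gives
$|U(z)-U(z')|\lesssim|Y|^\beta$.
\end{proof}

The submanifolds $\Sigma_z$ given by the lemma stay at a bounded distance from
$z\cdot\Hy^k$, and so they span the round spheres at infinity. Their
{\em Gauss lifts} to $Z$ are parameterized by the continuous map
$$
\Phi_g:Z\to Z
$$
which sends the class of $z$ to the tangent plane of $\Sigma_z$ at the point
with $b=e$. We call $\Phi_g$ the {\em conjugacy}, although we never use its
injectivity. It is a smooth function of $(z,U(z))$, while $w$ is a smooth
function of $(z,\Phi_g(z))$. It is surjective, being close to the
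diffeomorphism $\Phi_{g_0}$. Its Sobolev regularity is understood by means of
any embedding of $Z$ into a Euclidean space.

\begin{theorem}\label{main-conj}
For each $s>0$, $s\ne(k+1)/2$, there is a neighborhood of $g_0$ in which every
metric $g$ has the following property.
\begin{itemize}
\item[(1)] If $s<(k+1)/2$, then $\Phi_g$ is of class $H^s$.
\item[(2)] If $s>(k+1)/2$ and $\Phi_g$ is of class $H^s$, then $g$ has
constant sectional curvature.
\end{itemize}
\end{theorem}

The next theorem assumes nothing about the conjugacy. A foliation is of class
$C^\ell$ if it has an atlas of $C^\ell$ foliation charts.

\begin{theorem}\label{main-fol}
Let $\ell$ be the least integer greater than $(k+1)/2$. There is a
neighborhood of $g_0$ in which every metric $g$ has the following property. If
the Gauss lifts of the submanifolds $\Sigma_z$ are the leaves of a $C^\ell$
foliation of $Z$, then $g$ has constant sectional curvature.
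\end{theorem}

The proofs are completed in \ref{proof-conj} and \ref{proof-fol}.

Let us consider $n=3$, $0<\kappa<1$, and a metric $g$ of sectional curvature
at most $-1$. Each oriented Jordan curve in the ideal boundary of the
universal cover spans a unique complete embedded oriented disc of extrinsic
curvature $\kappa$, see \cite{La, Sm} and the statement in
\cite[Section 3.1]{Al}. The foliation $\cf_{\kappa,g}$ of the unit tangent
bundle constructed in \cite{ALS} consists of the Gauss lifts of the discs which
span the round circles. By the uniqueness, these are our $\Sigma_z$ for the
problem (H) with determinant $\lambda^2=\kappa$. Thus we obtain the following
answer to \cite[Question 5.1]{Al}.

\begin{corollary}
Let $n=3$ and $0<\kappa<1$. If $g$ as above is close enough to $g_0$ and
$\cf_{\kappa,g}$ is of class $C^2$, then $g$ has constant sectional curvature.
\end{corollary}

\section{The Jacobi operator on the frame bundle}\label{jacobi}

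The aim of this section is to control all derivatives of $w$ by those of
$Jw$. The functions $w$ considered here are equivariant and such that $U$ is
continuous.

\subsection{The norms}\label{norms}
Let $\Lambda=(1-\Delta_\cg)^{1/2}$, where $\Delta_\cg$ is the sum of the
squares of an orthonormal basis of $\fg$. It commutes with $\pi(K)$. We fix an
integer $m\ge3$ and numbers $0<s_0\le s_1<m$. For $0<\delta\le1$, the spectral
theorem gives
$$
|f|_\delta:=\|\min(1,(\delta\Lambda)^m)f\|_{L^2}\asymp
\inf_{f'}\bigl(\|f-f'\|_{L^2}+\delta^m\|f'\|_{H^m}\bigr).
$$
The first expression shows that this is a Hilbert norm. The second one shows
that $\pi(x)$ is bounded in it, uniformly in $\delta$ and locally uniformly in
$x\in G$. We apply the interior $L^2$-estimate for the Laplacian on $\Hy^k$ to
the function $b\mapsto\pi(b)w$ with values in this Hilbert space, and obtain
\begin{equation}\label{leafwise}
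|U|_\delta\lesssim|w|_\delta+|Jw|_\delta .
\end{equation}

For $0<t\le1$ we put
$$
\om(\delta)=\delta^{s_0}\max(\delta,t)^{s_1-s_0},\qquad
\|f\|_\om=\sup_\delta|f|_\delta/\om(\delta).
$$
For each $t$ this is a norm on the Besov space $B^{s_0}=B^{s_0}_{2,\infty}$,
and it increases to the norm of $B^{s_1}$ as $t\to0$. Recall that
$H^s\subset B^s\subset H^{s'}$ for $s'<s$. Since
$$
(\delta'/\delta)^{s_1}\le\om(\delta')/\om(\delta)\le(\delta'/\delta)^{s_0}
\qquad\text{for }\delta'\le\delta,
$$
the summation of two geometric series shows that, uniformly in $t$,
\begin{equation}\label{dyadic}
\|f\|_\om\asymp\sup_{\delta}\|1_{[1,2)}(\delta\Lambda)f\|_{L^2}/\om(\delta).
\end{equation}

The critical exponent results from the comparison of the exponents in the next
two lemmas.

\begin{lemma}\label{tube}
Let $\nu$ be a $K'$-invariant measure on $\fg\setminus\{0\}$ and let $S$ be a
$K'$-invariant Borel set. Then, for either sign,
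$$
\nu\{\xi\in S;\ \dist(\xi/|\xi|,\fg_{\pm1})\le\ep\}\lesssim\ep^{k-1}\nu(S).
$$
\end{lemma}
\begin{proof}
Put $\zeta=e_0\pm e_1$. As an endomorphism of $\R^{n,1}$, each unit element of
$\fg_{\pm1}$ has the same square, a non-zero multiple of $\zeta\otimes\zeta$.
Suppose that $|\xi|=1$ and that $\Ad(\ro)\xi$ and $\Ad(\ro')\xi$ are both
$\ep$-close to $\fg_{\pm1}$, where $\ro,\ro'\in K'$. Then $\ro'\ro^{-1}$ moves
$\zeta\otimes\zeta$, and hence $e_1\in S^{k-1}$, by $O(\ep)$. Thus the set of
all such $\ro'$ has Haar measure $O(\ep^{k-1})$. It remains to average over
$K'$.
\end{proof}

\begin{lemma}\label{continuation}
Let $(\Delta-k)u=0$ on $\Hy^k$. If $u(\ro a_r)=o(e^{-kr})$ as $r\to\infty$,
uniformly for $\ro$ in a non-empty open subset of $K'$, then $u=0$.
\end{lemma}
\begin{proof}
This is a well known kind of unique continuation at infinity. In the
half-space coordinates $(x,y)$, the function $v=y^{-k}u$ satisfies
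$v_{yy}+(k+2)y^{-1}v_y+\Delta_xv=0$. Therefore $v(x,|y|)$ is harmonic for
$y\in\R^{k+3}\setminus\{0\}$. It tends to zero along an open part of
$\{y=0\}$, where the singularity is consequently removable. There we have
$v=\sum v_j(x)y^{2j}$ with $v_0=0$ and
$2(j+1)(2j+k+3)v_{j+1}=-\Delta_xv_j$. So $u$ vanishes on an open set, and
everywhere by analyticity.
\end{proof}

\begin{theorem}\label{apriori}
Assume that $(k+1)/2\notin[s_0,s_1]$. There is a constant $C$, independent of
$t$, such that $\|w\|_\om\le C\|Jw\|_\om$ whenever $w\in B^{s_0}$.
\end{theorem}
\begin{proof}
Otherwise there are weights $\om_j$ and functions $w_j$ with
$\|w_j\|_{\om_j}=1$ and $\|Jw_j\|_{\om_j}\to0$. Integration by parts gives
$k\|w_j\|_{L^2}\le\|Jw_j\|_{L^2}\to0$. By (\ref{dyadic}) we can choose
$\delta_j$ so that the functions $v_j=w_j/\om_j(\delta_j)$ satisfy
$\|1_{[1,2)}(\delta_j\Lambda)v_j\|_{L^2}\gtrsim1$. Since
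$\om_j(\delta)\ge\delta^{s_1}$, we have $\delta_j\to0$ and
$\|v_j\|_{L^2}\lesssim\delta_j^{-s_1}$. Moreover, for each fixed $R>0$ and large
$j$,
$$
\|1_{[R,\infty)}(\delta_j\Lambda)v_j\|_{L^2}\lesssim\max(R^{-s_0},R^{-s_1}),
\qquad\|1_{[R,\infty)}(\delta_j\Lambda)Jv_j\|_{L^2}\to0 .
$$

We identify $T^*\cg$ with $\cg\times\fg$ by the Killing form. For
$\chi\in C_c^\infty(\fg\setminus\{0\})$, let $\Op_j(\chi)$ be its semiclassical
quantization with parameter $\delta_j$. These operators see $v_j$ only through a
spectral cut-off to an annulus, up to errors $O(\delta_j^\infty)$, and there the
sequence is bounded. Thus a subsequence has a semiclassical defect measure off
the zero section, see \cite[Chapters 5 and 14]{Zw}. Its image $\nu$ in
$\fg\setminus\{0\}$ satisfies
\begin{equation}\label{defect}
\|\Op_j(\chi)\pi(b)v_j\|_{L^2}^2\to\int|\chi(\Ad(b)\xi)|^2\,d\nu(\xi),
\qquad b\in G',
\end{equation}
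because principal symbols transform naturally under the diffeomorphism
$z\mapsto zb$. The measure $\nu$ is non-zero and $K'$-invariant, and
\begin{equation}\label{tails}
\nu\{|\xi|\ge R\}\lesssim\max(R^{-2s_0},R^{-2s_1}).
\end{equation}
For $X\in\so(n-k)$, the equivariance shows that $\delta_jXv_j$ is $\delta_j$
times a constant matrix applied to $v_j$. Hence $\nu$ is supported in
$\fg'\oplus\fq$.

Given $\chi$, the functions
$$
u_j(b)=\langle\Op_j(\chi)\pi(b)v_j,\Op_j(\chi)v_j\rangle
$$
on $\Hy^k$ are locally uniformly bounded, and $(\Delta-k)u_j\to0$ locally
uniformly. So a subsequence converges locally uniformly to a solution of
$(\Delta-k)u=0$ with $u(o)=\int|\chi|^2d\nu$. We distinguish two cases.

{\em Assume $s_0>(k+1)/2$.} Choose $\xi_0$ in the support of $\nu$. By the last
observation in \ref{frames}, there is $\ro_0\in K'$ such that
$\Ad(\ro_0^{-1})\xi_0$ has a non-zero component in $\fg_{-1}$. Take $\chi$ with
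$\chi(\xi_0)\ne0$ and with small support, and take $\ro$ close to $\ro_0$. If
$\chi(\Ad(\ro a_r)\xi)\ne0$, then
$$
\xi=e^r\eta_{-1}+\eta_0+e^{-r}\eta_1,\qquad
\eta_i\in\fg_i,\quad|\eta_i|\lesssim1,\quad|\eta_{-1}|\gtrsim1 .
$$
Thus $|\xi|\gtrsim e^r$ and $\xi/|\xi|$ lies within $O(e^{-r})$ of $\fg_{-1}$.
Now (\ref{defect}), (\ref{tails}) and Lemma \ref{tube} imply
$$
|u(\ro a_r)|\lesssim e^{-(s_0+(k-1)/2)r}=o(e^{-kr}).
$$
Lemma \ref{continuation} gives $u=0$, which contradicts $u(o)>0$.

{\em Assume $s_1<(k+1)/2$.} Choose a real function $\chi$ of $|\xi|$ with
$\int\chi^2d\nu>0$, and quantize it as a function of $\delta_j\Lambda$. Then $u$
is radial, and so $u(a_r)=u(o)\cosh r$. For fixed $r>0$ we use a dyadic
partition of unity to write $\chi^2=\sum\chi_i^2$, where
$0\le i\le r/\log2+O(1)$. On the support of $\chi_i(\eta)$ we require
$|\Ad(a_{-r})\eta|\asymp2^{-i}$ if $i>0$, and $|\Ad(a_{-r})\eta|\gtrsim1$ if
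$i=0$. By (\ref{defect}),
$$
|u(a_r)|\le\sum_i\Bigl(\int\chi_i^2(\Ad(a_r)\xi)\,d\nu\Bigr)^{1/2}
\Bigl(\int\chi_i^2\,d\nu\Bigr)^{1/2}.
$$
The first factor is $O(2^{is_1})$ by (\ref{tails}). The support of $\chi_i$
lies in a fixed annulus and within $O(2^{-i})$ of $\fg_1$, so the second factor
is $O(2^{-i(k-1)/2})$ by Lemma \ref{tube}. Consequently
$$
u(o)\cosh r\lesssim(1+r)\bigl(1+e^{(s_1-(k-1)/2)r}\bigr)=o(e^r),
$$
which is again a contradiction.
\end{proof}

Since no derivatives are lost, the estimate passes to the non-linear equation.
It is essential that the norm of $U$ in $B^{s_0}$ is only assumed to be finite.

\begin{lemma}\label{bootstrap}
Assume that $(k+1)/2\notin[s_0,s_1]$ and that $\|h\|_{C^{m+1}}$ is small enough.
If the solution from Lemma \ref{existence} satisfies $U\in B^{s_0}$, then
$$
\|U\|_{B^{s_1}}\lesssim\|h\|_{C^{m+1}} .
$$
\end{lemma}
\begin{proof}
Put $\ep=\|h\|_{C^{m+1}}$, so that $\|U\|_\infty\lesssim\ep$. We write
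(\ref{equation}) as $Jw=-Q(z,U)$. Let $U'=\psi(\delta\Lambda)U$, where
$\psi\in C_c^\infty(\R)$ equals one near zero. These semiclassical cut-offs are
uniformly bounded on $L^\infty$, and so
$$
\|U'\|_\infty\lesssim\ep,\qquad
\|U-U'\|_{L^2}+\delta^m\|U'\|_{H^m}\lesssim|U|_\delta .
$$
By (\ref{structure}) and the usual Moser estimates for compositions in
$H^m\cap L^\infty$,
\begin{gather*}
\|Q(\cdot,U)-Q(\cdot,U')\|_{L^2}\lesssim\ep\|U-U'\|_{L^2},\\
\|Q(\cdot,U')\|_{H^m}\lesssim\ep\|U'\|_{H^m}+\ep .
\end{gather*}
Thus $|Jw|_\delta\lesssim\ep|U|_\delta+\ep\delta^m$. Together with
(\ref{leafwise}) and Theorem \ref{apriori}, this yields
$\|U\|_\om\le C\ep\|U\|_\om+C\ep$, with $C$ independent of $t$. The left hand
side is finite, so $\|U\|_\om\le2C\ep$ for small $\ep$. Now let $t\to0$.
\end{proof}

\section{The regular conjugacies}\label{conjugacies}

The linearized equation $Jw+Dh=0$ always has a bounded solution. We shall
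construct a functional which vanishes on $Jw$ if $w$ is regular enough, but
which does not vanish on $Dh$.

\subsection{The Whittaker transform}\label{whittaker}
Let us write the elements of $\exp\fg_1$ as $n_x$, $x=(x_2,\dots,x_n)$, and put
$a(y)=a_{\log y}$. Then $n_xa(y)$ is the frame
$e_1=y\partial_y$, $e_j=y\partial_{x_j}$ at the point $(x,y)$ of the upper
half-space. Each $f\in C^\infty(\cg)$ has the spectral measure $\sigma_f$ on
$\R^{n-1}$ defined by
$$
\langle\pi(n_x)f,f\rangle=\int e^{i\xi\cdot x}\,d\sigma_f(\xi).
$$
The group $G_0=\{a(y)\ro;\ y>0,\ \ro\in\SO(n-1)\}$ transforms these measures by
dilations and rotations, and it acts transitively on $\R^{n-1}\setminus\{0\}$.
By differentiating this action we see that, away from zero, all derivatives of
$\sigma_f$ are measures, locally bounded by squares of Sobolev norms of $f$. So
$\sigma_f$ has a smooth density there.

The value of this density at $(0,\dots,0,1)$ is a continuous non-negative
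hermitian form in $f$. Let $W:C^\infty(\cg)\to\ch$ be the canonical map to the
associated Hilbert space. We define the smooth function $\hat f:G\to\ch$ by
$\hat f(z)=W(\pi(z)f)$. The transform commutes with right translations and with
the constant vector fields, and
\begin{equation}\label{character}
\hat f(n_xz)=e^{ix_n}\hat f(z).
\end{equation}
By Moore's theorem, \cite{Mo}, each non-compact closed subgroup of $G$ acts
ergodically on $\cg$. Thus the atom of $\sigma_f$ at zero comes from the mean
value $\bar f$ only, and the integration in polar coordinates gives
\begin{equation}\label{plancherel}
\int_{\SO(n-1)}\int_0^\infty|\hat f(a(y)\ro)|^2\,\frac{dy}y\,d\ro
=c\,\|f-\bar f\|_{L^2}^2,\qquad c>0 .
\end{equation}
Applying this to the derivatives of $f$ and using the Sobolev inequality on
$G_0$, we bound $\sup_y|\hat f(a(y))|$ by a Sobolev norm of $f$. According to
(\ref{character}), a suitable element of $\fg_1$ acts on $\hat f(a(y))$ as the
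multiplication by $iy$. Therefore $\hat f(a(y))$ also decays rapidly as
$y\to\infty$, and the integral
$$
I(f)=\int_0^\infty\hat f(a(y))\,dy
$$
defines a continuous map $I:H^{m_0}(\cg)\to\ch$ for some $m_0=m_0(n)$.

\begin{lemma}\label{obstruction}
Let $\SO(n-2)\subset K$ be the stabilizer of $e_1$ and $e_n$. If
$w\in H^{m_0+2}$ is $K'$-invariant, then $I(\pi(\ro)Jw)=0$ for all
$\ro\in\SO(n-2)$.
\end{lemma}
\begin{proof}
By density we may assume that $w$ is smooth. The function
$b\mapsto\hat w(\ro b)$ on $\Hy^k$ depends on $y$ only, by (\ref{character}). On
such functions $\Delta-k=(\theta+1)(\theta-k)$, where $\theta=y\partial_y$. As
$\ro$ commutes with $a(y)$, our integral equals
$\bigl[y(\theta-k)\hat w(a(y)\ro)\bigr]_0^\infty=0$.
\end{proof}

\subsection{Normalized deformations}\label{normalized}
A symmetric $2$-tensor is called {\em TT} if it is trace-free and
divergence-free. We say that $h$ is {\em normalized} if it is the sum of a
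TT-tensor and of $fg_0$, where $f$ has mean value zero. Such $h$ is the
orthogonal sum of its {\em components} $h_i$. Each of them is either a multiple
of $g_0$ or TT, satisfies $\nabla^*\nabla h_i=\mu_ih_i$ with $\mu_i>0$, and
different components of the same type have different eigenvalues.

Let $V_i\subset L^2(\cg)$ be the closed $G$-invariant subspace generated by the
coefficients of $h_i$, viewed as functions of the frame. These subspaces are
mutually orthogonal. For components of the same type this holds because the
Casimir operator acts on $V_i$ by $-\mu_i$ plus a constant depending on the type.
Next, let $f$ be a function on $M$ and let $h$ be TT. Then the functions
$z\mapsto\langle\pi(z)h_{ab},f\rangle$ are the coefficients of a smooth
$K$-invariant TT-tensor on $\Hy^n$. It has the form
$\psi(r)(dr^2-g_0/n)$, and the vanishing of the divergence says that
$\psi\sinh^nr$ is constant. So $\psi=0$, as required.

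\begin{theorem}\label{stability}
There is $m_1=m_1(n)$ such that
$$
\|h\|_{L^2}\lesssim\|Jw+Dh\|_{H^{m_1}}
$$
for all smooth normalized $h$ and all equivariant $w\in H^{m_1+2}$.
\end{theorem}
\begin{proof}
The orthogonal projection $\Pi_i$ onto $V_i$ commutes with $\pi(G)$ and with the
constant vector fields. By \ref{normalized}, it maps $F=Jw+Dh$ to
$J\Pi_iw+Dh_i$. In Appendix \ref{app} we prove that
\begin{equation}\label{lower}
\|h_i\|_{L^2}\lesssim(1+\mu_i)^{p}\max_{\ro\in\SO(n-2)}|I(\pi(\ro)Dh_i)|
\end{equation}
for an integer $p=p(n)$, uniformly in $i$. By Lemma \ref{obstruction} we may
replace $Dh_i$ by $\Pi_iF$ on the right. Using the Casimir operator again, we
arrive at
$$
\|h_i\|_{L^2}\lesssim(1+\mu_i)^p\|\Pi_iF\|_{H^{m_0}}\lesssim
\|\Pi_iF\|_{H^{m_0+2p}} .
$$
The sum of the squares gives the claim with $m_1=m_0+2p$.
\end{proof}

\subsection{Proof of Theorem \ref{main-conj}}\label{proof-conj}
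By Lemma \ref{existence} we have $U\in C^{1/2}\subset B^{1/2}$. Lemma
\ref{bootstrap} with $s_0=1/2$ and $\max(s,1/2)<s_1<(k+1)/2$ gives
$U\in H^s\cap L^\infty$. This proves (1).

In (2) we may assume $s<n$, and we know that $w\in H^s$. All derivatives of $w$
along the leaves are bounded. So the interpolation in foliation charts of
$\cf_0$ shows that $U\in H^{s_0}$ for any fixed $s_0$ with $(k+1)/2<s_0<s$. We
choose $m=m(n)$ so large that $B^{m-1}(\cg)\subset C^{m_1+n}(\cg)$. Lemma
\ref{bootstrap} yields
\begin{equation}\label{small}
\|U\|_{C^{m_1+n}}\lesssim\|h\|_{C^{m+1}} .
\end{equation}

Next we normalize $h$. For a small vector field $X$ on $M$ put
$\varphi(x)=\exp_xX(x)$, and consider the divergence of the trace-free part of
$\varphi^*g$. Its linearization in $X$ at $(0,g_0)$ is the conformal Killing
Laplacian. This elliptic operator is invertible, since $M$ has no conformal
Killing fields. The expression is a $C^1$ map
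$C^{j+2,1/2}\times C^{j+4,1/2}\to C^{j,1/2}$ of $(X,g)$, for any $j$. So the
implicit function theorem provides a diffeomorphism $\varphi$ close to the
identity, smooth by elliptic regularity, for which the divergence vanishes.
Then $c\,\varphi^*g-g_0$ is normalized for a suitable constant $c$ close to one.
It is as small as we like in any given $C^j$-norm, provided $g$ is close enough
to $g_0$ in $C^{j+5}$.

The preimages of the $\Sigma_z$ under the lift of $\varphi$ solve our problem for
$c\,\varphi^*g$, with $\lambda$ replaced by $c^{-1/2}\lambda$. They are small
graphs, so they are the solutions from Lemma \ref{existence}. By (\ref{small})
and the implicit function theorem, their defining function on $\cg$ is of class
$C^n$. Thus the new metric again satisfies the hypothesis of (2), and hence
(\ref{small}). So we may assume that $h$ itself is normalized.

Finally, we expand (\ref{equation}) to the first order in $(h,U)$ and get
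$$
\|Jw+Dh\|_{C^{m_1}}\lesssim(\|U\|_{C^{m_1}}+\|h\|_{C^{m_1+2}})^2 .
$$
Theorem \ref{stability}, the estimate (\ref{small}), and the interpolation on $M$
imply
$$
\|h\|_{L^2}\lesssim\|h\|_{C^{m+1}}^2\lesssim\|h\|^2_{H^{m+n+1}}\lesssim
\|h\|_{L^2}\|h\|_{H^{2(m+n+1)}} .
$$
If the last factor is small enough, then $h=0$. Thus the original metric is
homothetic to $g_0$.\qed

\section{The smooth foliations}\label{foliations}

Two smooth foliations may well be conjugate by a map which is merely
continuous. We shall see that this cannot happen in our situation. Throughout
this section we assume that the Gauss lifts are the leaves of a $C^\ell$
foliation $\cf$, with $\ell\ge2$ as in Theorem \ref{main-fol}.

\subsection{The transversal derivative}\label{transversal}
Let us fix a large exponent $p<\infty$, depending on $n$ only, and then $\beta<1$
such that $s=(1-\frac2p)\beta+\frac2p\cdot\frac54>1$. If $g$ is close enough to
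$g_0$, then $U\in C^\beta\cap B^{5/4}$ by Lemmas \ref{existence} and
\ref{bootstrap}. The H\"older inequality for the Littlewood--Paley pieces shows
$U\in B^s_{p,\infty}\subset W^{1,p}$.

We cover $Z$ by finitely many foliation boxes of $\cf$. By composing their
transversal coordinates with $\Phi_g$ and with the projection $\cg\to Z$, we
obtain maps
$$
\phi_\alpha:O_\alpha\to\R^{\dim\fq},\qquad
\phi_\alpha\in W^{1,p}_{\mathrm{loc}}\cap C^\beta_{\mathrm{loc}},
$$
where the open sets $O_\alpha$ cover $\cg$. These maps are $K'$-invariant and
they are annihilated by $\fg'\oplus\so(n-k)$. Their remaining derivatives form
the linear maps
$$
B_\alpha(z):\fq\to\R^{\dim\fq},\qquad Y\mapsto Y\phi_\alpha(z).
$$
We also fix a smooth partition of unity $\chi_\alpha$ subordinate to the cover,
and we write $a=a_1$.

Near each $z_0\in O_\alpha$ with $z_0a\in O_{\alpha'}$ we have
\begin{equation}\label{holonomy}
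\phi_\alpha(z)=f(\phi_{\alpha'}(za)),\qquad
B_\alpha(z)=df\circ B_{\alpha'}(za)\circ\Ad(a^{-1}),
\end{equation}
where the local $C^\ell$ diffeomorphism $f$ is the holonomy of $\cf$ along the
image of the path $z_0a_r$, $0\le r\le1$. The same formulae hold with $a$
replaced by the identity, and then $f$ is a change of the transversal
coordinates. Finitely many such relations cover any compact set.

\begin{lemma}\label{determinant}
The functions $\log|\det B_\alpha|$ are locally essentially bounded.
\end{lemma}
\begin{proof}
Locally, $\phi_\alpha$ factors through a continuous $W^{1,p}$ map between open
sets in $\R^{\dim\fq}$. For $p>\dim\fq$, the measure of the image of such a map
is at most the integral of the absolute value of its Jacobian, \cite{MM}. Since
$\Phi_g$ is surjective, the set where $\det B_\alpha\ne0$ has positive measure.
By (\ref{holonomy}) this set is independent of $\alpha$ and $a$-invariant. Hence
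it has full measure, by Moore's theorem.

Put $\psi=\sum\chi_\alpha\log|\det B_\alpha|$. According to (\ref{holonomy}), the
differences $\psi-\log|\det B_\alpha|$ and the function $c(z)=\psi(za)-\psi(z)$
agree almost everywhere with locally H\"older continuous functions. For
$x\in\exp\fg_1$ we have
$$
\psi(zx)-\psi(z)=\psi(zxa^j)-\psi(za^j)-\sum_{i<j}\bigl(c(zxa^i)-c(za^i)\bigr).
$$
The elements $a^{-j}xa^j$ tend to the identity exponentially fast. So the first
difference on the right tends to zero in measure, and the sum is uniformly
bounded. Thus $\|\pi(x)\psi-\psi\|_\infty$ is bounded for $x$ in compact subsets
of $\exp\fg_1$. The same argument with $a^{-1}$ applies to $\exp\fg_{-1}$.

These two subgroups generate $G$, and each compact subset of $G$ lies in a finite
product of their compact subsets. Therefore the bound holds on all compact
subsets of $G$. Since $\cg$ is compact, Fubini's theorem shows that $\psi$ is
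essentially bounded.
\end{proof}

\begin{lemma}\label{step}
There is $C=C(n)$ with the following property. If $1\le j<\ell$, $q>C$, and all
$\phi_\alpha$ belong to $W^{j,q}_{\mathrm{loc}}$, then they belong to
$W^{j+1,q/C}_{\mathrm{loc}}$.
\end{lemma}
\begin{proof}
By Lemma \ref{determinant} and Cramer's rule,
$B_\alpha^{-1}\in L_{\mathrm{loc}}^{q/\dim\fq}$. Let $Y\in\fg_1\cap\fq$ and let
$\Delta_t=\pi(\exp tY)-1$ for small $t$. We consider the $\fq$-valued function
$$
E_t=\sum_\alpha\chi_\alpha B_\alpha^{-1}\Delta_tY^j\phi_\alpha
$$
on $\cg$. Since $\exp(tY)a=a\exp(tY/e)$, the chain rule applied to
(\ref{holonomy}) gives
$$
Y^j\phi_\alpha(z)=e^{-j}\,df\cdot(Y^j\phi_{\alpha'})(za)+T(z).
$$
Here $T$ is a polynomial in the derivatives of $f$ of order at most $j$,
evaluated at $\phi_{\alpha'}(za)$, and in the $(Y^i\phi_{\alpha'})(za)$ with
$i<j$. As $f$ is of class $C^{j+1}$, both $T$ and $df$ have a derivative along
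$Y$ in $L^{q/(j+1)}_{\mathrm{loc}}$. Now we apply $B_\alpha^{-1}\Delta_t$ and use
the identity $B_\alpha(z)^{-1}df=\Ad(a)B_{\alpha'}(za)^{-1}$. This yields
\begin{equation}\label{recursion}
(B_\alpha^{-1}\Delta_tY^j\phi_\alpha)(z)=
e^{-j}\Ad(a)\,(B_{\alpha'}^{-1}\Delta_{t/e}Y^j\phi_{\alpha'})(za)+O(t).
\end{equation}
The error is measured in $L^{q'}_{\mathrm{loc}}$, where $q/q'$ is bounded in
terms of $n$.

We multiply (\ref{recursion}) by $\chi_\alpha(z)\chi_{\alpha'}(za)$ and sum over
both indices. The norm of $\Ad(a)$ is $e$ and $j\ge1$, so that
$$
\|E_t\|_{L^{q'}}\le\|E_{t/e}\|_{L^{q'}}+O(t).
$$
Moreover $E_t\to0$ in $L^{q'}$ as $t\to0$, by the continuity of translations.
The iteration therefore gives $\|E_t\|_{L^{q'}}=O(t)$.

The computation leading to (\ref{recursion}), with $a$ replaced by the identity,
shows $B_\alpha^{-1}\Delta_tY^j\phi_\alpha=E_t+O(t)$ on $O_\alpha$. After
multiplication by $B_\alpha$ we obtain
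$Y^{j+1}\phi_\alpha\in L^{q/C}_{\mathrm{loc}}$. By the $K'$-invariance, this also
holds for the $K'$-conjugates of $Y$, and these span $\fq$ as $Y$ varies. It
holds trivially for the elements of $\fg'\oplus\so(n-k)$. Thus it holds for all
members $Y_i$ of a basis of $\fg$. The system $(Y_i^{j+1})_i$ has injective
symbol, and the claim follows from the elliptic regularity in $L^{q/C}$.
\end{proof}

\subsection{Proof of Theorem \ref{main-fol}}\label{proof-fol}
We take $p>C^{\ell}\dim\cg$ in \ref{transversal}. Lemma \ref{step}, applied
$\ell-1$ times, gives $\phi_\alpha\in W^{\ell,q}_{\mathrm{loc}}$ with
$q>\dim\cg$.

The plaques of $\cf$ near $\Phi_g(z_0)$ project to a $C^\ell$ family of
submanifolds of $M$, parameterized by the transversal coordinate. The one
through $\Phi_g(z_0)$ is a piece of $\Sigma_{z_0}$, so it is transversal to the
normal disc of $z_0\cdot\Hy^k$ at $z_0\cdot o$. For $z$ near $z_0$, the value
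$w(z)$ is determined by the intersection of the normal disc at $z$ with the
submanifold whose parameter is $\phi_\alpha(z)$. By the implicit function
theorem, $w(z)=\Theta(z,\phi_\alpha(z))$ with $\Theta$ of class $C^\ell$.

Thus $w\in H^\ell$. As in \ref{proof-conj}, interpolation shows that $U$ and
$\Phi_g$ are of class $H^{\ell-1/4}$. Since $\ell-1/4>(k+1)/2$, Theorem
\ref{main-conj} applies. All smallness conditions on $h$ were independent of the
foliation charts of $\cf$.\qed

\section{Final remarks and conclusions}

\subsection{Relation to other results}
The earlier rigidity theorems for these families of surfaces concern their areas,
energies, or growth rates, see \cite{CMN, LN, ALS, ALS2}, and also \cite{ALLS} for
Radon transforms and boundary area rigidity. Our theorems assume no information
of this kind. For geodesic flows, Sobolev thresholds above which the Anosov
splitting is smooth were established in \cite{GGP} by means of radial estimates.
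Lemma \ref{bootstrap} is a counterpart for an equation which is elliptic along
higher-dimensional leaves. On flat tori, by contrast, a single Diophantine minimal
foliation persists smoothly under all small perturbations, see \cite{Ng} and the
references to Moser's work therein.

\subsection{The origin of the methods}
The proof of Theorem \ref{apriori} follows the general pattern of proving
estimates by rescaling, cf. \cite{Si}. Representation theory was applied to
deformations of hyperbolic metrics in \cite{Fl}, and invariant distributions
appear as obstructions to smooth solvability in \cite{FF}. The normalization in
\ref{normalized} is York's decomposition. The passage from a linear estimate with
loss of derivatives to local rigidity, by gauge fixing and interpolation, is the
scheme of \cite{CDS, GL}. Lemmas \ref{determinant} and \ref{step} adapt the
arguments of Liv\v sic regularity theory, cf. \cite{Li, PW}.

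\subsection{Sharpness and open questions}
Let $s(g)$ be the supremum of all $s$ for which $\Phi_g$ is of class $H^s$.
Theorem \ref{main-conj} says that $s(g)\to(k+1)/2$ as $g$ tends to $g_0$ through
metrics of non-constant curvature. So this exponent cannot be improved. We do not
know whether the order $\ell$ in Theorem \ref{main-fol} is optimal. The question
from \cite{Al} remains open for negatively curved metrics outside our
neighborhood.

\appendix
\section{The Whittaker integrals}\label{app}

Here we prove (\ref{lower}). Let $h$ be a single component and let $\mu$ be its
eigenvalue. The transforms of the coefficients of $h$ define an $\ch$-valued
tensor field $\hat h$ on $\Hy^n$. It satisfies the same natural linear equations
as $h$, and the transform of $Dh$ is $D\hat h$. In the frame from
\ref{whittaker}, its coefficients are $e^{ix_n}$ times functions of $y$ which
decay at infinity. We omit the hats and the factor $e^{ix_n}$.

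\subsection{The eigentensors}
For $j,a,b\ge2$ we have $\nabla_{e_j}e_a=\delta_{ja}e_1$ and
$\nabla_{e_j}e_1=-e_j$, while the frame is parallel along $e_1$. Thus
$\nabla_1=\theta$ and
\begin{equation}\label{nabla}
\begin{gathered}
\nabla_jh_{11}=e_jh_{11}+2h_{1j},\qquad
\nabla_jh_{1a}=e_jh_{1a}+h_{ja}-\delta_{ja}h_{11},\\
\nabla_jh_{ab}=e_jh_{ab}-\delta_{ja}h_{1b}-\delta_{jb}h_{1a},
\end{gathered}
\end{equation}
where $e_j$ acts by $iy\delta_{jn}$. For $\mu'>0$, the decaying solutions of
\begin{equation}\label{bessel}
(\theta^2-(n-1)\theta+\mu'-y^2)\Psi=0
\end{equation}
are the multiples of $\Psi=y^{(n-1)/2}K_\sigma(y)$, where
$\sigma^2=(n-1)^2/4-\mu'$. This real function and its $\theta$-derivatives vanish
to a positive order at zero.

If $h=fg_0$, then $f=\Psi v$ with $\mu'=\mu$ and $v\in\ch$.

Let $h$ be TT and put $(d^\nabla h)_{ijl}=\nabla_ih_{jl}-\nabla_jh_{il}$. The
integration by parts on $M$ gives
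\begin{equation}\label{weitz}
\tfrac12\|d^\nabla h\|_{L^2}^2=(\mu-n)\|h\|^2_{L^2},
\end{equation}
and so $\mu\ge n$. Write $A=h_{11}$, $B=h_{1n}$, $C=h_{nn}$, and $V_a=h_{1a}$ for
$2\le a\le n-1$. By (\ref{nabla}), the TT condition implies
\begin{equation}\label{div}
(\theta-n)A+iyB=0,\quad(\theta-n)B+iyC=0,\quad(\theta-n)V_a+iyh_{na}=0 .
\end{equation}
With the help of these relations, the components $11$ and $1a$ of the eigenvalue
equation become
\begin{gather*}
(\theta^2-(n+3)\theta+2n+\mu-y^2)A=0,\\
(\theta^2-(n+1)\theta+n-2+\mu-y^2)V_a=0 .
\end{gather*}
Therefore $A=y^2\Psi v$ and $V_a=y\Psi v_a$, with $\mu'=\mu-2$ and $v,v_a\in\ch$.

On $\cg$, the functions $f$ and $h_{11}$ in the two respective cases are
$\SO(n-1)$-invariant, they have mean value zero, and their $L^2$-norms are fixed
multiples of $\|h\|_{L^2}$. So (\ref{plancherel}) implies in both cases
\begin{equation}\label{size}
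\|h\|_{L^2}^2\lesssim|v|^2\int_0^\infty(1+y^4)\Psi^2\,\frac{dy}y .
\end{equation}

We shall use the transform $F^\flat(\tau)=\int_0^\infty F(y)e^{i\tau y}\,dy/y$,
which obeys the rules $(iyF)^\flat=(F^\flat)'$ and
$(\theta F)^\flat=-\tau(F^\flat)'$. Put $\phi=\Psi^\flat$. By (\ref{bessel}), the
derivative $\psi=\phi^{(j)}$ satisfies
\begin{equation}\label{ode}
(1+\tau^2)\psi''+(n+2j)\tau\psi'+c_j\psi=0,\qquad c_j=\mu'+j(n+j-1).
\end{equation}

\begin{lemma}\label{nonzero}
There is $p=p(n)$ such that, locally uniformly in $\tau\ge0$,
$$
\|h\|_{L^2}\lesssim(1+\mu)^p\,|\phi^{(j)}(\tau)v|,\qquad j=0,2 .
$$
\end{lemma}
\begin{proof}
For $b>|\operatorname{Re}\sigma|$ we have, by \cite[6.561.16, 6.576.4]{GR},
\begin{gather*}
\int_0^\infty y^bK_\sigma\,\frac{dy}y=
2^{b-2}\,\Gamma\Bigl(\frac{b+\sigma}2\Bigr)\Gamma\Bigl(\frac{b-\sigma}2\Bigr),\\
\int_0^\infty y^{2b}K_\sigma^2\,\frac{dy}y=
2^{2b-3}\,\frac{\Gamma(b)^2\Gamma(b+\sigma)\Gamma(b-\sigma)}{\Gamma(2b)} .
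\end{gather*}
In particular, the moments $M_j=\int y^j\Psi\,dy/y$ are positive. The numbers
$\mu'$ are bounded away from zero. Thus Stirling's formula shows that each
$M_j$, as well as the square root of the integral in (\ref{size}), is comparable
to a fixed power of $1+\mu$ times $e^{-\pi|\operatorname{Im}\sigma|/2}$.

The function $\psi=\phi^{(j)}$ has the initial values $\psi(0)=i^jM_j$ and
$\psi'(0)=i^{j+1}M_{j+1}$. The equation (\ref{ode}) is real, so the Wronskian
identity reads
$$
\operatorname{Im}(\bar\psi\psi')=(1+\tau^2)^{-(n+2j)/2}M_jM_{j+1}.
$$
Moreover, $(1+\tau^2)|\psi'|^2+c_j|\psi|^2$ is non-increasing for $\tau\ge0$. Hence
$$
|\psi(\tau)|\gtrsim M_jM_{j+1}(M_{j+1}^2+c_jM_j^2)^{-1/2},
$$
and the claim follows from (\ref{size}).
\end{proof}

\subsection{The hypersurfaces}
Let $k=n-1$, $\tau=\sinh d$ and $c=1/\cosh d$, so that $\lambda=c\tau$. The
unperturbed hypersurface is $x_n=\tau y$, its normal is $\nn=c(e_n-\tau e_1)$, and
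its height coordinate is proportional to that of $\Hy^k$. Up to a non-zero
constant, $I(Dh)$ is therefore the value $(\dot H^\flat)'(\tau)$, with $\dot H$
from (\ref{D-hyp}). The coefficients of $\dot H$ are kept fixed in this
differentiation.

For $h=fg_0$ we have $2\dot H=kc(iy-\tau\theta-\tau)f$, and so
\begin{equation}\label{conformal}
2(\dot H^\flat)'=kc\,(1+\tau^2)\,\phi''(\tau)v .
\end{equation}
For a TT-tensor, (\ref{D-hyp}) reduces to
$2\dot H=\nabla_\nn h_{\nn\nn}+(n+1)\lambda h_{\nn\nn}$. By (\ref{nabla}), this
is
\begin{gather*}
2\dot H=c^3\bigl((iy-\tau\theta+(n+1)\tau)S_1-2S_2\bigr),\\
S_1=C-2\tau B+\tau^2A,\qquad S_2=\tau(C-A)+(1-\tau^2)B .
\end{gather*}
Let $\alpha,\beta,\gamma$ be the transforms $A^\flat,B^\flat,C^\flat$. From
$A=y^2\Psi v$ and (\ref{div}) we get
$$
\alpha=-\phi''v,\quad\beta=\tau\alpha-(n-1)\phi'v,\quad
\beta'=\tau\alpha'+n\alpha,\quad\gamma'=\tau\beta'+n\beta .
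$$
It follows that $(S_1^\flat)''=n(n+1)\alpha$,
$(S_1^\flat)'=n(\beta-\tau\alpha)$, and $(S_2^\flat)'=n(\alpha+\tau\beta)$.
Consequently
\begin{align*}
2c^{-3}(\dot H^\flat)'
&=(1+\tau^2)(S_1^\flat)''+(n+2)\tau(S_1^\flat)'-2(S_2^\flat)'\\
&=n\bigl((n-1-\tau^2)\alpha+n\tau\beta\bigr)\\
&=-n(n-1)\bigl((1+\tau^2)\phi''+n\tau\phi'\bigr)v
=n(n-1)(\mu-2)\,\phi(\tau)v .
\end{align*}
Since $\mu\ge n\ge3$, Lemma \ref{nonzero} proves (\ref{lower}) for both types.

\subsection{The higher codimensions}
Let $k\le n-2$, so that $n\ge4$ and $\tau=0$. For $h=fg_0$ we have
$(Dh)_n=-\frac k2iyf$, and we conclude as in (\ref{conformal}). For a TT-tensor,
(\ref{D-min}) and (\ref{nabla}) give
$$
(Dh)_n=(\theta-k)B-\frac{iy}2\Bigl(A+\sum_{j=2}^kh_{jj}\Bigr),\qquad
(Dh)_{n-1}=(\theta-k)V_{n-1} .
$$
The average over $\ro\in\SO(n-2)$ replaces the sum by $-\epsilon(A+C)$, where
$\epsilon=(k-1)/(n-2)<1$. At $\tau=0$ we have $\beta'=n\alpha$,
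$\gamma''=n(n+1)\alpha$, and $\alpha''=-(\mu+2n)\alpha$ by (\ref{ode}). Thus the
average of $i\,I(\pi(\ro)(Dh)_n)$ equals
$$
-(k+1)\beta'-\tfrac12\bigl((1-\epsilon)\alpha''-\epsilon\gamma''\bigr)
=\tfrac12\bigl(nk-(1-\epsilon)(\mu-n)\bigr)\phi''(0)v .
$$
The spectrum is discrete, so Lemma \ref{nonzero} proves (\ref{lower}) for all
eigenvalues except possibly $\mu=n+nk/(1-\epsilon)$.

The eigenspace for this value has finite dimension. So it suffices to show that
$h=0$ if all $I(\pi(\ro)Dh)$ vanish. The components $(Dh)_{n-1}$ give
$(k+1)M_2v_a=0$, i.e. $V_a=0$ for $2\le a\le n-1$. By (\ref{nabla}), this implies
$$
(d^\nabla\hat h)_{ij1}=e_i\hat h_{1j}-e_j\hat h_{1i}=0,\qquad2\le i,j\le n .
$$
The functions $(d^\nabla h)_{ij1}$ on $\cg$ have mean value zero and span an
$\SO(n-1)$-invariant space, so they vanish by (\ref{plancherel}). In other words,
$d^\nabla h$ vanishes on all orthonormal triples.

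Now $d^\nabla h$ is skew in the first two indices and trace-free, and its
complete alternation is zero. Such tensors form an irreducible
$\operatorname{O}(n)$-module. Those which vanish on all orthonormal triples form
a submodule, which does not contain
$(e_1\wedge e_2)\otimes e_3+(e_1\wedge e_3)\otimes e_2$. Hence $d^\nabla h=0$.
Since $\mu>n$, (\ref{weitz}) gives $h=0$, and (\ref{lower}) is proved.

\end{document}
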